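\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\mc}{\mathcal}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\rd}{\operatorname{rd}}
\newcommand{\Disc}{\operatorname{Disc}}

\title{Power savings in the bipartite distinct distances problem}
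\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D(m,n)$ be the least number of distinct distances between a set of $m$
points and a set of $n\ge m$ points in the plane. We prove that
$D(m,n)\ll (m/n)^c\,n/\sqrt{\log n}$ for an absolute constant $c>0$. With
Mathialagan's lower bound, this shows that $D(m,n)=n^{1-o(1)}$ if and only if
$m=n^{1-o(1)}$. We also improve Elekes's bound $O(m^2)$ by a power when
$m\ge n^{1/3+\varepsilon}$, and we construct $n$ points having only $n^{1-c}$
distinct distances from three non-collinear points. The constructions use high
powers of a split prime in a Golod--Shafarevich tower, the idea behind the
recent counterexample to the unit distance conjecture.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For finite sets $P,Q\subset\R^2$, write
$\Delta(P,Q):=\{|x-y|:x\in P,\ y\in Q\}$. Let $D(m,n)$ be the minimum of
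$|\Delta(P,Q)|$ over all $P,Q$ with $|P|=m$ and $|Q|=n$. This function is
non-decreasing in each variable. Our main result is the following.

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ such that, for all $2\le m\le n$,
\[
D(m,n)\le C\Big(\frac mn\Big)^{c}\frac{n}{\sqrt{\log n}}.
\]
\end{theorem}

A variant of the construction applies near $m=n^{1/3}$.

\begin{theorem}\label{thm:collinear}
There are absolute constants $c,C>0$ such that, for all $n^{1/3}\le m\le n$,
\[
D(m,n)\le C\Big(\frac n{m^3}\Big)^{c}m^2.
\]
\end{theorem}

We can also prescribe the smaller set. The next statement is already of
interest when $P$ consists of three non-collinear points.

\begin{theorem}\label{thm:pins}
Let $P\subset\R^2$ be a finite set of points with algebraic coordinates. There
is a constant $c=c(P)>0$ such that, for every sufficiently large $n$, some set
$Q\subset\R^2$ of $n$ points satisfies $|\Delta(P,Q)|\le n^{1-c}$.
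\end{theorem}

We allow $P$ and $Q$ to meet. Requiring them to be disjoint affects only the
constants, since one can construct a slightly larger $Q$ and then delete $P$.

\subsection{History of the problem}

Erd\H{o}s \cite{Erdos} observed that a square grid with $n$ points has
$O(n/\sqrt{\log n})$ distinct distances. Guth and Katz \cite{GK} proved that
every set of $n$ points has $\Omega(n/\log n)$. The order of the bipartite
quantity $D(m,n)$ is a long-standing open question; see \cite{BMP,Sheffer}.

Elekes \cite{Elekes}, answering a question of Erd\H{o}s, Lov\'asz, and
Vesztergombi \cite{ELV}, found that very unbalanced pairs can do much better
than the grid. He showed that $D(m,n)\ll\sqrt{mn}$ for $2\le m\le n^{1/3}$. At
the end of this range, his example is
\begin{equation}\label{eq:elekes}
P=\{(a,0):1\le a\le m\},\qquad
Q=\{(x,\sqrt v):1\le x\le m,\ 1\le v\le m^2\},
\end{equation}
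with integers $a,x,v$. It gives $D(m,m^3)\le 2m^2$. Mathialagan \cite{Mat}
proved that Elekes's bound is sharp for $2\le m\le n^{1/3}$, and that
\begin{equation}\label{eq:lower}
D(m,n)\gg\frac{\sqrt{mn}}{\log n}\qquad(2\le m\le n).
\end{equation}

In the remaining range $n^{1/3}\le m\le n$, the best upper bound that we know of
in the literature comes from taking subsets of the two classical examples:
\begin{equation}\label{eq:old}
D(m,n)\ll\min\Big(m^2,\ \frac n{\sqrt{\log n}}\Big).
\end{equation}
This left open whether $D(m,n)$ is nearly linear in $n$ as soon as
$m\ge\sqrt n$. Theorem~\ref{thm:main} and \eqref{eq:lower} together locate the
threshold.

\begin{corollary}\label{cor:threshold}
Let $n\to\infty$ with $2\le m\le n$. Then $D(m,n)=n^{1-o(1)}$ if and only if
$m=n^{1-o(1)}$.
\end{corollary}

More generally, Theorems~\ref{thm:main} and~\ref{thm:collinear} improve
\eqref{eq:old} by a power of $n$ whenever
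$n^{1/3+\varepsilon}\le m\le n^{1-\varepsilon}$. They also give
$D(m,n)=o(n/\sqrt{\log n})$ whenever $m=o(n)$.

The case of three points has its own history. If $P$ consists of three equally
spaced collinear points, Elekes's construction gives
$|\Delta(P,Q)|\ll\sqrt n$. For three non-collinear points, Elekes and Szab\'o
\cite{ES} proved a lower bound $n^{1/2+c}$, as an application of the theorem
that now carries their names. Sharir and Solymosi \cite{SS} improved it to
$\Omega(n^{6/11})$; see also \cite{SZ}. Theorem~\ref{thm:pins} shows that no
lower bound of the form $n^{1-o(1)}$ is possible. We know of no earlier example
with a power saving.

\subsection{Sketch of the proof}

Let $q=5^k$, and consider the $k+1$ ideals
\[
\fa_j=\big((2+i)^j(2-i)^{k-j}\big)\subset\Z[i],\qquad 0\le j\le k.
\]
Each is a rotated copy of the grid $\sqrt q\,\Z^2$, and each contains $q\Z[i]$.
So the squared distance from a point of $q\Z[i]$ to a point of any $\fa_j$ is a
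multiple of $q$. These grids overlap little. In a large disc, take $P$ to be
their common sublattice and $Q$ to be their union. Then $Q$ is about $k+1$ times
as large as a single grid, but $\Delta(P,Q)$ contains only distances that a
single grid already has. The price is that $P$ is sparser than each grid by a
factor $q$.

Over $\Q$ this trade gains only the logarithm of $n/m$. Now replace $\Z[i]$ by
the integers of $F(i)$, where $F$ is a totally real field of degree $d$ in which
a fixed prime $p\equiv1\bmod4$ splits completely. With $q=p^k$, there are
$(k+1)^d$ ideals in place of $k+1$, and the price is $q^d$. For fixed $k$ and
growing $d$, the gain is a fixed power of the price.

Counting lattice points in dimension $2d$ loses a factor that is exponential in
$d$, with a base depending on the root discriminant. In a Golod--Shafarevich
tower this base is bounded. It does not depend on $k$, so one large fixed $k$
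outweighs it. To keep the factor $\sqrt{\log n}$, we need a version of Landau's
upper bound for sums of two squares that is uniform in the tower.

Theorem~\ref{thm:collinear} uses the same union of ideals on the other side of
the pair, in place of the set $P$ in \eqref{eq:elekes}.

\subsection{Context for the proof}

The use of fields of growing degree, with bounded root discriminant and split
primes, comes from OpenAI's counterexample to the unit distance conjecture
\cite{OpenAI}. We follow the account of Alon, Bloom, Gowers, Litt, Sawin,
Shankar, Tsimerman, Wang, and Wood \cite{Remarks}. From it we take our tower,
the family of ideals in Lemma~\ref{lem:union}, and Sawin's idea of raising a
single split prime to a high power. There, the ideals are sorted into ideal
classes in order to produce elements of absolute value one. Here we take their
union, and the class group plays no role. The towers rest on work of Golod and
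Shafarevich \cite{GS}; much stronger splitting results are due to Hajir, Maire,
and Ramakrishna \cite{HMR}.

Three later applications of these towers are close to ours. Bloom, Sawin,
Schildkraut, and Zhelezov \cite{BSSZ} disproved the sum-product conjecture over
$\R$; our counts of lattice points and units are variants of theirs. Pohoata
\cite{Pohoata} used congruence restrictions at split primes to show that
$x+y+(x-y)^2$ can take only $|A|^{2-c}$ values on $A\times A$. The proof of
Theorem~\ref{thm:collinear} exploits a similar phenomenon for $(a-x)^2+v$. Lee,
Pohoata, and Zhu \cite{LPZ} used split primes to build planar sets in which
every large subset has a frequently repeated distance.

\subsection{Organization of the paper}

Section~\ref{sec:proof} contains the proofs of the three theorems.
Section~\ref{sec:reflections} discusses the limits of the method and what
remains open.

\section{Proof and further overview}\label{sec:proof}

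\subsection{Statements of Main Lemmas}

We state the arithmetic input and three counting lemmas, and then deduce the
theorems from them.

For a number field $E$ of degree $g$, let $\rd(E):=|\Disc E|^{1/g}$. We use the
standard inequality $\rd(E_1E_2)\le\rd(E_1)\rd(E_2)$. Put
\[
\|x\|:=\max_{\sigma\colon E\hookrightarrow\C}|\sigma(x)|,\qquad
B_E(R):=\{x\in E:\|x\|\le R\}.
\]
Ideals are non-zero ideals of $\O_E$, and $N\fa$ is the absolute norm of $\fa$.
We identify $\R^2$ with $\C$. Throughout,
\[
p:=101,\qquad \delta:=2\cdot3\cdot5\cdot7\cdot11\cdot13\cdot17.
\]

\begin{proposition}[Cf.\ \cite{Remarks}]\label{prop:tower}
For every $d\in\{1,2,4,8,\dots\}$ there is a totally real field $F_d\subset\R$ of
degree $d$, in which $p$ splits completely, such that $\rd(F_d)$ and
$\rd(F_d(i))$ are at most $\delta$.
\end{proposition}

\begin{proof}
Consider the maximal totally real pro-$2$ extension of $\Q$ that is unramified
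outside $\{3,5,7,11,13,17\}$ and in which $101$ splits completely. It is
infinite. This is shown in \cite[proof of Theorem 1.1]{Remarks} using the
Golod--Shafarevich theorem. A finite $2$-group has subgroups of every index
dividing its order, so this extension has a subfield $F_d$ of each degree
$d=2^j$. The ramification is tame, so $\rd(F_d)\le\delta/2$. Finally,
$\rd(\Q(i))=2$.
\end{proof}

The first lemma is standard geometry of numbers.

\begin{lemma}\label{lem:count}
Let $E$ be a number field of degree $g$, let $\fa$ be an ideal, and let $R>0$.
Then
\[
|\fa\cap B_E(R)|\ge\frac{R^g}{\rd(E)^{g/2}N\fa}.
\]
If $R^g\ge N\fa$, then also $|\fa\cap B_E(R)|\le(3R)^g/N\fa$.
\end{lemma}

The second lemma is the source of the gain.

\begin{lemma}\label{lem:union}
Let $E$ be a number field of degree $g$. Let
$\fp_1,\fp_1',\dots,\fp_s,\fp_s'$ be distinct prime ideals above one rational
prime, with $N\fp_j=N\fp_j'$ for each $j$. For an integer $k\ge1$, let
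\[
\mc A:=\Big\{\prod_{j=1}^s\fp_j^{a_j}(\fp_j')^{k-a_j}:
0\le a_1,\dots,a_s\le k\Big\}.
\]
This is a family of $(k+1)^s$ ideals, each of norm $H:=\prod_j(N\fp_j)^k$. If
$R^g\ge H^2$, then
\[
\Big|B_E(R)\cap\bigcup_{\fa\in\mc A}\fa\Big|
\ge\frac{(k+1)^s}{H}\Big(\frac R{6\rd(E)}\Big)^g.
\]
\end{lemma}

The last lemma is needed only for the factor $\sqrt{\log n}$ in
Theorem~\ref{thm:main}. Call an ideal of a real number field $F$
\emph{admissible} if it has even valuation at every prime that is inert in
$F(i)$.

\begin{lemma}\label{lem:landau}
There is an absolute constant $C_1\ge1$ with the following property. Let $F$ be
a totally real field of degree $d$ with $\rd(F(i))\le\delta$, and let $Y\ge3$.
Then the number of non-zero $\alpha\in\O_F\cap B_F(Y)$ that generate an
admissible ideal is at most
\[
C_1^d\,\frac{Y^d}{\sqrt{\log(Y^d)}}.
\]
\end{lemma}

\begin{remark}
Apart from the size condition on $R$, the losses in these lemmas are independent
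of $k$. We may therefore choose $k$ after all of them are known.
\end{remark}

We record two facts about a number field $F\subset\R$ and the field
$K=F(i)\subset\C$. Complex conjugation is the non-trivial automorphism of $K/F$.
First, for $z\in K$, the squared Euclidean length $|z|^2=z\bar z$ lies in $F$ and
satisfies
\begin{equation}\label{eq:house}
\|z\bar z\|\le\|z\|\,\|\bar z\|=\|z\|^2.
\end{equation}
Second, $-1$ is a square in $\Q_p$, because $p\equiv1\bmod4$. Hence every prime
$\fp$ of $F$ above $p$ splits in $K$ as $\fP\overline\fP$, with
$\fP\ne\overline\fP$ and $N\fP=N\overline\fP=N\fp$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\lambda:=8C_1$. Fix an integer $k$ with $k+1\ge36\delta^2\lambda$, and put
\[
q:=p^k,\qquad L:=\lambda q\delta,\qquad c:=\frac{\log2}{2\log L}.
\]
These are absolute constants, with $q\ge\lambda$ and $c\le1/2$. If $n/m<L$, then
the theorem follows from the grid bound $D(n,n)\ll n/\sqrt{\log n}$. Otherwise,
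let $d$ be the largest power of two with $L^d\le n/m$. Since $L^{2d}>n/m$, we
have
\begin{equation}\label{eq:d}
2^{-d}\le(m/n)^c.
\end{equation}

Let $F:=F_d$ and $K:=F(i)$. The primes of $K$ above $p$ form $d$ conjugate pairs
$\fP_j,\overline\fP_j$, and each has norm $p$. Let $\mc A$ be the family of
Lemma~\ref{lem:union} formed from these pairs. Here $g=2d$, $s=d$, and $H=q^d$.
Every $\fa\in\mc A$ satisfies
\[
\fa\bar\fa=q\O_K\subseteq\fa.
\]
Put $X:=n^{1/d}/\lambda$ and $R:=\sqrt{qX}$. From $n^{1/d}\ge L$ we get $X\ge q$,
and hence $R\ge q$. Since $L\ge\lambda^2$, we also get $X^d\ge\sqrt n$. Define
two subsets of $K\subset\C$ by
\[
P:=B_K(R)\cap q\O_K,\qquad Q:=B_K(R)\cap\bigcup_{\fa\in\mc A}\fa.
\]
Lemmas~\ref{lem:count} and~\ref{lem:union} give
\[
|P|\ge\Big(\frac X{q\delta}\Big)^d=\frac n{L^d}\ge m,\qquad
|Q|\ge\Big(\frac{(k+1)X}{36\delta^2}\Big)^d\ge(\lambda X)^d=n.
\]

Let $x\in P$ and $y\in Q$ be distinct, and choose $\fa\in\mc A$ containing $y$.
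Then $x-y\in\fa$, so
\[
|x-y|^2\in\fa\bar\fa\cap F=q\O_F.
\]
Thus $\alpha:=|x-y|^2/q$ is a non-zero element of $\O_F$. By \eqref{eq:house},
$\|\alpha\|\le4R^2/q=4X$. If a prime $\fl$ of $F$ is inert in $K$, then $\fl$
does not divide $q$, and the valuation of $\alpha$ at $\fl$ is twice the
valuation of $x-y$ at $\fl\O_K$. So $(\alpha)$ is admissible. Allowing also for
the distance $0$, Lemma~\ref{lem:landau} gives
\[
|\Delta(P,Q)|\le1+\frac{(4C_1X)^d}{\sqrt{\log((4X)^d)}}
\le1+\sqrt2\cdot2^{-d}\,\frac n{\sqrt{\log n}}.
\]
Now apply \eqref{eq:d}. The term $1$ is absorbed into the constant, because
$(m/n)^cn\ge\sqrt n$. Passing to subsets of $P$ and $Q$ of sizes $m$ and $n$
completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:collinear}]
Fix an integer $k$ with $k+1\ge450\cdot36^2\delta^4$, and put
\[
q:=p^k,\qquad\mu:=\frac{k+1}{36\delta^2},\qquad L:=\mu^3q^3\delta^2,\qquad
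c:=\frac{\log2}{2\log L}.
\]
If $m^3/n<L$, then the theorem follows from \eqref{eq:elekes}. Otherwise, let $d$
be the largest power of two with $L^d\le m^3/n$, so that $2^{-d}\le(n/m^3)^c$.

This time take $F:=F_{2d}$. Divide its $2d$ primes above $p$ into $d$ pairs in
any way, and let $\mc A$ be the resulting family of ideals of $\O_F$. Again
$g=2d$, $s=d$, and $H=q^d$, and every $\fa\in\mc A$ contains $q\O_F$. Put
$X:=m^{1/d}/\mu$ and $R:=\sqrt{qX}$. From $m^{1/d}\ge L^{1/3}\ge\mu q$ we get
$R\ge q$. Define
\begin{align*}
P&:=\Big\{(a,0):a\in B_F(R)\cap\bigcup_{\fa\in\mc A}\fa\Big\},\\
Q&:=\big\{(x,y)\in\R^2:x\in q\O_F\cap B_F(R),\ y^2\in V\big\},
\end{align*}
where $V:=q^2\O_F\cap B_F(R^2)$.

Lemma~\ref{lem:union} gives $|P|\ge(\mu X)^d=m$. The set $V\subset\R$ is symmetric
about $0$, so exactly $|V|$ real numbers $y$ satisfy $y^2\in V$. By
Lemma~\ref{lem:count},
\[
|Q|\ge\frac{R^{2d}}{\delta^dq^{2d}}\cdot\frac{R^{4d}}{\delta^dq^{4d}}
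=\Big(\frac{X^3}{q^3\delta^2}\Big)^d=\frac{m^3}{L^d}\ge n.
\]

Let $(a,0)\in P$ with $a\in\fa\in\mc A$, and let $(x,y)\in Q$. Then $a-x\in\fa$
and $y^2\in q^2\O_F\subseteq\fa^2$. Hence
\[
(a-x)^2+y^2\in\fa^2\cap B_F(5R^2).
\]
We have $N(\fa^2)=q^{2d}\le(5R^2)^{2d}$. So, by Lemma~\ref{lem:count}, the set on
the right has at most $(15R^2/q)^{2d}=(225X^2)^d$ elements. Summing over
$\fa\in\mc A$ gives
\[
|\Delta(P,Q)|\le\big(225(k+1)X^2\big)^d
=\Big(\frac{225\cdot36^2\delta^4}{k+1}\Big)^dm^2
\le2^{-d}m^2\le\Big(\frac n{m^3}\Big)^cm^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pins}]
The statement is invariant under dilations. We may therefore assume that the
coordinates of the points of $P$ lie in $\O_{E_0}$, where $E_0\subset\R$ is a
number field of degree $e$. Regard $P$ as a subset of $E_0(i)$, and choose
$h\ge1$ with $\|x\|\le h$ for all $x\in P$. Put $\delta':=\delta\rd(E_0)$ and
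$\lambda:=2\cdot12^e$. Fix an integer $k$ with $k+1\ge\lambda(6\delta')^{2e}$, and
put
\[
q:=p^k,\qquad L:=\lambda(qh)^{2e},\qquad c:=\frac{\log2}{2\log L}.
\]
For $n\ge L$, let $d$ be the largest power of two with $L^d\le n$, so that
$2^{-d}\le n^{-c}$.

Let $F:=E_0F_d\subset\R$ and $K:=F(i)$. Then $f:=[F:\Q]\le de$ and
$\rd(K)\le\delta'$. Above each of the $d$ primes of $F_d$ dividing $p$, choose
one prime $\fp_j$ of $F$. Write $\fp_j\O_K=\fP_j\overline\fP_j$, and let $\mc A$
be the family of Lemma~\ref{lem:union} formed from these $d$ pairs. The ideal
$\fq:=\prod_j\fp_j^k$ divides $q\O_F$, so $H=N\fq\le q^f$. Every $\fa\in\mc A$
satisfies
\[
q\O_K\subseteq\fq\O_K=\fa\bar\fa\subseteq\fa.
\]
Define $R>0$ by $R^{2f}/H=n/\lambda^d$. Then
$R^{2f}\ge(L/\lambda)^d\ge(qh)^{2f}$, so $R\ge qh$. In particular $R^{2f}\ge H^2$.
By Lemma~\ref{lem:union}, the set $Q:=B_K(R)\cap\bigcup_{\fa\in\mc A}\fa$
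satisfies
\[
|Q|\ge\frac{(k+1)^d}{(6\delta')^{2de}}\cdot\frac n{\lambda^d}\ge n.
\]

The dilate $qP$ lies in $q\O_K\cap B_K(R)$. For $x\in qP$ and $y\in Q$, the
difference $x-y$ lies in some $\fa\in\mc A$. Since $\fq\O_K\cap F=\fq$, it follows
from \eqref{eq:house} that $|x-y|^2\in\fq\cap B_F(4R^2)$. Lemma~\ref{lem:count}
now gives
\[
|\Delta(qP,Q)|\le\frac{(12R^2)^f}{H}\le\frac{12^{de}}{\lambda^d}\,n
=2^{-d}n\le n^{1-c}.
\]
Any $n$ points of $q^{-1}Q$ form the required set.
\end{proof}

\subsection{Proofs of Main Lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Embed $\fa$ as a lattice in $\R^{r_1}\times\C^{r_2}$, where $r_1+2r_2=g$. Its
covolume is $2^{-r_2}\rd(E)^{g/2}N\fa$. The sup-norm ball of radius $R/2$ has
volume $R^g(\pi/4)^{r_2}$. By averaging, some translate of this ball contains at
least
\[
\frac{(\pi/2)^{r_2}R^g}{\rd(E)^{g/2}N\fa}
\]
lattice points. Subtracting one of these points from all of them gives the lower
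bound.

For the upper bound, put $\rho:=(N\fa)^{1/g}$. Every non-zero $x\in\fa$ has
$|N_{E/\Q}(x)|\ge N\fa$, and so $\|x\|\ge\rho$. The open balls of radius $\rho/2$
about the points of $\fa\cap B_E(R)$ are therefore disjoint, and they lie in the
ball of radius $R+\rho/2$. Comparing volumes, there are at most $(2R/\rho+1)^g$ of
them. This is at most $(3R/\rho)^g$ when $R\ge\rho$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:union}]
For $a\in\{0,\dots,k\}^s$, let $\fa_a$ be the corresponding ideal and let
$A_a:=\fa_a\cap B_E(R)$. Lemma~\ref{lem:count} gives
\[
\sum_a|A_a|\ge\frac{(k+1)^sR^g}{\rd(E)^{g/2}H}.
\]
In the ideal $\fa_a\cap\fa_b$, the exponent of $\fp_j$ is $\max(a_j,b_j)$ and the
exponent of $\fp_j'$ is $k-\min(a_j,b_j)$. Hence
\[
N(\fa_a\cap\fa_b)=H\prod_{j=1}^s(N\fp_j)^{|a_j-b_j|}\le H^2\le R^g.
\]
So the upper bound of Lemma~\ref{lem:count} applies. Since $N\fp_j\ge2$ and
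$\sum_{t\in\Z}2^{-|t|}=3$, it gives
\[
\sum_{a,b}|A_a\cap A_b|
\le\frac{(3R)^g}H\sum_{a,b}\prod_{j=1}^s2^{-|a_j-b_j|}
\le\frac{(3R)^g}H\,3^s(k+1)^s.
\]
By the Cauchy--Schwarz inequality,
\[
\Big|\bigcup_aA_a\Big|
\ge\frac{\big(\sum_a|A_a|\big)^2}{\sum_{a,b}|A_a\cap A_b|}
\ge\frac{(k+1)^sR^g}{3^{g+s}\rd(E)^gH}.
\]
The $2s$ primes lie above one rational prime, so $2s\le g$ and $3^{g+s}\le6^g$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:landau}]
Let $K:=F(i)$ and $Z:=Y^d\ge3$, and let $\mc N$ be the set of admissible ideals of
$\O_F$. The letter $C$ denotes an absolute constant that may change from line to
line.

\smallskip\noindent\emph{Step 1: the zeta function of $K$.}
The function
\[
\xi(s):=s(s-1)|\Disc K|^{s/2}\big((2\pi)^{-s}\Gamma(s)\big)^d\zeta_K(s)
\]
is entire, and its zeros $\rho$ satisfy $0<\operatorname{Re}\rho<1$. For real
$s>1$, the Hadamard factorization gives the classical identity (see \cite{Stark})
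\[
\frac{\xi'(s)}{\xi(s)}=\sum_\rho\operatorname{Re}\frac1{s-\rho}.
\]
The right side is non-negative, so $\xi(s)\le\xi(2)$ for $1<s\le2$. In this range
$\Gamma(s)\ge1/2$. Also $\zeta_K(2)\le\zeta(2)^{2d}$ and
$|\Disc K|^{1/2}\le\delta^d$. It follows that
\begin{equation}\label{eq:zeta}
\zeta_K(s)\le\frac{2\big(2\delta\zeta(2)^2\big)^d}{s-1}\qquad(1<s\le2).
\end{equation}

\smallskip\noindent\emph{Step 2: a sum over admissible ideals.}
Let $G(s):=\sum_{\fa\in\mc N}(N\fa)^{-s}$ for $s>1$. Consider the Euler factor of
$G(s)^2/\zeta_K(s)$ at a prime $\fl$ of $F$. It equals $1$ if $\fl$ splits in $K$,
and it equals $(1-(N\fl)^{-2s})^{-1}$ if $\fl$ is inert. If $\fl$ ramifies, it
equals $(1-(N\fl)^{-s})^{-1}\le2$. Ramified primes lie above $2$, so there are at
most $d$ of them. Hence
\[
G(s)^2\le\big(2\zeta(2)\big)^d\zeta_K(s).
\]
Take $s=1+1/\log Z$. By \eqref{eq:zeta},
\begin{equation}\label{eq:S}
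S:=\sum_{\substack{\fa\in\mc N\\N\fa\le Z}}\frac1{N\fa}
\le\exp(1)\,G(s)\le C^d\sqrt{\log Z}.
\end{equation}

\smallskip\noindent\emph{Step 3: a change of weight.}
We next bound
\[
T:=\sum_{\substack{\fa\in\mc N\\N\fa\le Z}}\frac1{\sqrt{N\fa}},
\]
following the standard argument for non-negative multiplicative functions (see
\cite[Chapter 0]{HT}). Write $\log Z=\log(Z/N\fa)+\log N\fa$. Since
$\log u\le2\sqrt u$, the first term contributes at most $2\sqrt Z\,S$ to $T\log Z$.

The second term is the sum of $\log N(\fl^j)$ over the prime powers $\fl^j$ that
exactly divide $\fa$. For each of these, $\fa=\fl^j\fb$ with $\fb\in\mc N$. At most
$d$ ideals of the form $\fl^j$ have any given norm. So the second term contributes
at most
\[
\sum_{\substack{\fb\in\mc N\\N\fb\le Z}}\frac d{\sqrt{N\fb}}
\sum_{\substack{w\le Z/N\fb\\w\text{ a prime power}}}\frac{\log w}{\sqrt w}.
\]
By Chebyshev's estimate and partial summation, the inner sum is
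$O(\sqrt{Z/N\fb})$. The whole expression is therefore $O(d\sqrt Z\,S)$. With
\eqref{eq:S}, we obtain
\begin{equation}\label{eq:T}
T\le C^d\,\frac{\sqrt Z}{\sqrt{\log Z}}.
\end{equation}

\smallskip\noindent\emph{Step 4: from ideals to elements.}
Fix an ideal $\fa$. To each generator $\alpha$ of $\fa$ in $B_F(Y)$, attach the
vector
\[
w(\alpha):=\big(\log(Y/|\sigma(\alpha)|)\big)_{\sigma\colon F\hookrightarrow\R}
\in[0,\infty)^d.
\]
Its coordinates sum to $\log(Z/N\fa)$. In particular, there is no such generator
unless $N\fa\le Z$.

Suppose that $\alpha$ and $\beta$ are two such generators and $\alpha\ne\pm\beta$.
Then $u:=\alpha/\beta$ is a unit and $u-u^{-1}$ is a non-zero algebraic integer. So
some real embedding $\sigma$ has $|\sigma(u)-\sigma(u)^{-1}|\ge1$. This forces
\[
\big|\log|\sigma(u)|\big|\ge\log\frac{1+\sqrt5}2>\frac13.
\]
Hence each half-open cube $\frac13(\nu+[0,1)^d)$, with $\nu\in\Z_{\ge0}^d$, contains
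$w(\alpha)$ for at most two generators $\alpha$. Consequently
\[
\sum_\alpha\exp\Big(-\frac12\sum_\sigma w(\alpha)_\sigma\Big)
\le2\Big(\sum_{t\ge0}\exp(-t/6)\Big)^d\le2\cdot7^d.
\]
Every term on the left equals $\sqrt{N\fa/Z}$. So $\fa$ has at most
$2\cdot7^d\sqrt{Z/N\fa}$ generators in $B_F(Y)$. Summing over $\fa\in\mc N$, the
number of elements to be counted is at most $2\cdot7^d\sqrt Z\,T$. The lemma now
follows from \eqref{eq:T}.
\end{proof}

\section{Reflections}\label{sec:reflections}

Sawin explains in \cite{Remarks} why towers are unlikely to help with the usual
distinct distances problem. There one saves by excluding residue classes at inert
primes. A prime $\fp$ then contributes a factor of only about $1+1/N\fp$, which is
too little to pay for the discriminant. In the unbalanced problem, a split prime
contributes a factor $k+1$, as it does for unit distances. The difference is that
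we never need to control the distance between two points of the large set. Two
such points usually lie in different ideals of $\mc A$, and their squared distance
need not be divisible by $q$.

For the same reason, our argument gives nothing new when $m=n$. It does not decide
Erd\H{o}s's question of whether $D(n,n)=o(n/\sqrt{\log n})$, although it gives this
bound for $D(m,n)$ whenever $m=o(n)$.

We also do not determine the exact order of $D(m,n)$. Theorem~\ref{thm:main} and
\eqref{eq:lower} show that
\[
\Big(\frac mn\Big)^{1/2}\frac n{\log n}\ll D(m,n)
\ll\Big(\frac mn\Big)^{c}\frac n{\sqrt{\log n}}.
\]
Thus, up to logarithmic factors, the saving over $n$ lies between two fixed powers
of $n/m$. Our value of $c$ is effective but tiny. The towers and sharper counting
in \cite{Sawin} should increase it considerably, but we see no way to approach
$1/2$.

Finally, Theorem~\ref{thm:pins} applies to every configuration that is similar to
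one with algebraic coordinates. We do not know whether a power saving is possible
for a triangle whose angles have algebraically independent tangents, apart from
the relation forced by their sum.

\end{document}
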